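# An integral prismatic–étale comparison theorem and independence of the semistable model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tian compared the Breuil–Kisin cohomology of an analytic prismatic $F$-crystal on a semistable formal scheme with the cohomology of its local system, after inverting $\mu$. We prove a comparison in which $\mu$ is not inverted and the étale side still depends only on the generic fibre and the local system. It is an isomorphism for locally free crystals, and an isomorphism up to bounded $(p,\mu)$-power torsion in general. Consequently $A_{\inf}$-cohomology, with all its torsion, is a functor of the generic fibre. This answers a question of Česnavičius and Koshikawa on de Rham lattices.

## 1. Introduction

Let $K/\mathbb Q_p$ be complete and discretely valued, with perfect residue field $k$ and uniformizer $\pi$. Put $C=\widehat{\overline K}$, $A=A_{\inf}(\mathcal O_C)$ and $\mathfrak S=W(k)[[u]]$. We use the notation
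$$q=[\epsilon],\quad \mu=q-1,\quad \xi=\mu/\varphi^{-1}(\mu),\quad \tilde\xi=\varphi(\xi),\quad J=(p,\mu),\quad \varpi=\zeta_p-1 .$$
The pro-étale sheaf $W(\widehat{\mathcal O}^{\flat+})$ is denoted by $\mathbb A$.

Let $X$ be a quasi-compact separated semistable formal scheme over $\mathcal O_K$. Analytic $F$-crystals $\mathcal E$ on its log prismatic site correspond to semistable $\mathbb Z_p$-local systems $T$ on $X_\eta$ [DLMS]. Tian [T] extends $\mathcal E$ canonically to a complete crystal $j_*\mathcal E$, whose cohomology relative to $\mathfrak S$ is denoted by $R\Gamma_{\mathfrak S}(X,\mathcal E)$. Put
$$R\Gamma_A(X,\mathcal E)=\big(R\Gamma_{\mathfrak S}(X,\mathcal E)\otimes^L_{\mathfrak S}A\big)^\wedge_J .$$

### Previously known results

Tian's main theorem [T, Thm. 0.4] is the isomorphism
$$R\Gamma_A(X,\mathcal E)[1/\mu]\simeq R\Gamma(X_{C,\mathrm{proet}},T\otimes\mathbb A)[1/\mu].\tag{1.1}$$
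As in [BMS], we take cohomology of $T\otimes\mathbb A$ to be derived $p$-completed. For proper $X$ the right side is $R\Gamma_{\mathrm{et}}(X_C,T)\otimes A[1/\mu]$. The proper case was known earlier for smooth $X$ [GR] and for constant coefficients [CK, KY].

For smooth formal schemes and locally free crystals, Tsuji [Ts] has since identified prismatic cohomology integrally with the $A_{\inf}$-cohomology with coefficients of [MT]. Diao, Duan and Yao [DDY] develop the latter theory in the logarithmic setting and prove étale, de Rham and crystalline comparisons. They also reprove the $C_{\rm st}$ conjecture with coefficients, which Du, Moon and Shimizu had obtained using (1.1); see [DDY, §1]. In these theories $L\eta_\mu$ is applied on the formal model, so the integral cohomology is defined in terms of the model.

Česnavičius and Koshikawa ask in [CK, §1.1] whether two proper semistable models of a variety define the same lattice in its de Rham cohomology. Extending [BMS], they prove this when the log de Rham cohomology of both models is torsion free in the relevant degrees [CK, Thm. 8.7]. I know of no earlier result removing that hypothesis. Related lattices in the cohomology of the structure sheaf are studied in [MRS].

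### New results

For a smooth rigid space $V$ over $C$, let $\lambda:V_{\mathrm{proet}}\to V_{\mathrm{an}}$ be the projection to the topological space of the adic space $V$. For a sheaf of $\mathbb A$-modules $\mathbb M$ on which $p,\mu$ is a regular sequence, define
$$\Phi_n(V,\mathbb M)=R\Gamma\big(V_{\mathrm{an}},L\eta_\mu R\lambda_*(\mathbb M/p^n)\big),\qquad \Phi(V,\mathbb M)=R\varprojlim_n\Phi_n(V,\mathbb M).$$
Let $\Xi(T)\subset T\otimes\mathbb B_{\rm dR}$ be the de Rham lattice of $T$ (see §7), and put
$$\mathbb M(T)=\{x\in T\otimes\mathbb A[1/\mu]\ :\ \varphi^r(x)\in\Xi(T)\text{ for all }r\ge0\}.$$
For example, $\mathbb M(\mathbb Z_p)=\mathbb A$. No formal model enters these definitions.

**Theorem A.** *Let $X,\mathcal E,T$ be as above. Properness is not assumed.*

1. *If $j_*\mathcal E$ is locally free, for example if $T=\mathbb Z_p$, there is a canonical isomorphism in $D(A)$*
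$$R\Gamma_A(X,\mathcal E)\simeq\Phi(X_C,\mathbb M(T)).$$
2. *For arbitrary $\mathcal E$, the two sides are joined by maps whose cones have each cohomology group killed by a power of $J$. In particular they are canonically isomorphic over the complement of the closed point of $\operatorname{Spec}A$.*

*These isomorphisms commute with Frobenius and $\operatorname{Gal}(\overline K/K)$. Inverting $\mu$ gives (1.1).*

**Corollary B.** *Let $X,Y$ be proper semistable formal schemes over $\mathcal O_K$.*

1. *Every morphism $f:Y_\eta\to X_\eta$ induces, functorially, a map $R\Gamma_{A_{\inf}}(X)\to R\Gamma_{A_{\inf}}(Y)$. The pullback $f^*:H^i_{\rm dR}(X_\eta)\to H^i_{\rm dR}(Y_\eta)$ sends the image of $H^i_{\log\rm dR}(X/\mathcal O_K)$ into the image of $H^i_{\log\rm dR}(Y/\mathcal O_K)$. Thus the question of [CK, §1.1] has a positive answer.*
2. *The isomorphism classes of the modules $H^i_{\log\rm dR}(X/\mathcal O_K)$, $H^i_{\log\rm cris}(X_k/W(k))$ and $H^i_{\mathfrak S}(X,\mathcal O)$ depend only on $X_\eta$. Among models on which $j_*\mathcal E$ is locally free, that of $H^i_{\mathfrak S}(X,\mathcal E)$ depends only on $(X_\eta,T)$.*
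3. *The log Hodge numbers $\dim_kH^i(X_k,\Omega^j_{\log})$ depend only on $X_\eta$.*

I do not claim Theorem A(1) without local freeness, nor that the isomorphisms in Corollary B(2) are canonical.

The main ingredient is the following vanishing theorem. The vanishing is exact, with no almost mathematics in the statement.

**Theorem C.** *Let $\mathfrak Y$ be an affine semistable formal scheme over $\mathcal O_C$, and let $\mathbb B=\mathbb A/(p^a,\mu^b)$ with $a,b\geq1$. Then*
$$H^i(\mathfrak Y_{\eta,\mathrm{an}},R^j\lambda_*\mathbb B)=0\qquad(i>0,\ j\ge0).$$

It is analogous to the vanishing theorems of Bartenwerfer and van der Put on polydiscs; see [MRS, §3]. Sections 3 and 4 prove Theorem C, Sections 5–7 prove Theorem A, and Section 8 proves Corollary B.

## 2. Conventions

Rigid spaces are smooth, quasi-compact and separated, and are viewed as adic spaces. Cohomology of period sheaves is taken on the pro-étale site of [Sch]. For a complex $Q$, the symbol $Q/f$ denotes the cone of $f$. Limits and totalizations are derived.

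**Décalage.** Write $L\eta=L\eta_\mu$. We use the following natural statements from [BMS, §6], valid for modules and for sheaves.

- **(D1)** $H^j(L\eta Q)\cong H^j(Q)/H^j(Q)[\mu]$.
- **(D2)** $(L\eta Q)/\mu$ is the Bockstein complex $(H^\bullet(Q/\mu),\beta)$.
- **(D3)** If $Q\in D^{\ge0}$ and $H^0(Q)[\mu]=0$, there is a map $L\eta Q\to Q$. The group $H^j$ of its cone is killed by $\mu^{j+1}$.
- **(D4)** $L\eta$ commutes with inverse images. Hence there is a map $L\eta R\Gamma\to R\Gamma L\eta$.

**Torsion period sheaves.** The sequence $p,\mu$ is regular on $\mathbb A$, and $\theta\varphi^{-1}$ identifies $\mathbb A/J$ with $\mathcal O^+/\varpi$. So $\mathbb B$ and $\mathbb A/J^m$ are iterated extensions of $\mathcal O^+/\varpi$. They come from the étale site, and their cohomology may be computed there [Sch, Cor. 3.17].

**Geometric points.** A geometric point is $s=\operatorname{Spa}(L,L^+)$, where $L$ is the completed algebraic closure of a residue field. All local rings of $L^+$ are strictly henselian. Étale sheaves on $s$ are sheaves on $|s|=\operatorname{Spec}(L^+/\varpi)$.

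Stalks of étale higher direct images are computed by base change to $s$ [Hu, Prop. 2.6.1]. This base change preserves completed algebraic closures of residue fields, so it pulls $\mathcal O^+/\varpi$ back to $\mathcal O^+/\varpi$.

**Models.** The ringed space $(|V|,\mathcal O^+/\varpi)$ is the limit of the reductions modulo $\varpi$ of the admissible formal models of $V$. Cohomology commutes with such limits of spectral spaces and the corresponding colimits of sheaves. A quasi-compact morphism of admissible formal schemes becomes flat after an admissible blow-up of the base and passage to the strict transform [BL, Thm. 4.1].

## 3. The projective line

The primitive comparison theorem gives an almost version of the next statement. We need the exact version, a question raised in general after [Bh2, Thm. 4.15]. The proof uses the method of Beilinson and Bhatt of making cohomology divisible by $p$ on covers [Be, Bh1]. We trivialize Tate twists by $\epsilon$.

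**Proposition 3.1.** *For a rigid space $V$ over $C$, the classes $1$ and $c_1=c_1(\mathcal O(1))$ give an isomorphism*
$$R\Gamma(V,\mathbb B)\oplus R\Gamma(V,\mathbb B)[-2]\xrightarrow{\sim}R\Gamma(\mathbb P^1_V,\mathbb B).$$

*Proof.* By dévissage and passage to stalks, it suffices to treat $\mathcal O^+/\varpi$ on $\mathbb P^1_s$, where $s=\operatorname{Spa}(L,L^+)$. For an étale $\mathbb F_p$-sheaf $F$ on the scheme $\mathbb P^1_L$, consider
$$\tau_F:R\Gamma(\mathbb P^1_L,F)\otimes_{\mathbb F_p} L^+/\varpi\longrightarrow R\Gamma(\mathbb P^1_{s,\mathrm{et}},F^{\rm ad}\otimes_{\mathbb F_p}\mathcal O^+/\varpi).$$
We must show that $\tau_{\mathbb F_p}$ is an isomorphism. Both sides are exact in $F$ and commute with filtered colimits.

Fix an algebraic closure $\Omega$ of $L(t)$. Let $g:Y\to\mathbb P^1_L$ run through the normalizations in its finite subextensions, and let $Y^{\rm ad}$ be the associated adic space over $s$. We first prove
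$$\varinjlim_Y R\Gamma(Y^{\rm ad}_{\mathrm{et}},\mathcal O^+/\varpi)=L^+/\varpi.\tag{3.1}$$

*Step 1: étale cohomology may be replaced by analytic cohomology in this colimit.* Both colimits are the cohomology of complexes of sheaves on $\varprojlim|Y^{\rm ad}|$. We compare their stalks at a point $y=(y_Y)$.

Let $(L_y,L_y^+)$ be the completed union of the residue fields of the $y_Y$. The field $L_y$ contains $L$ or $\Omega$ as a dense subfield, so it is algebraically closed. The affinoid neighbourhoods of the $y_Y$ have limit $\operatorname{Spa}(L_y,L_y^+)$ in Huber's sense. Étale cohomology commutes with this limit [Hu, §2.4]. So both stalks are $L_y^+/\varpi$, in degree $0$.

*Step 2: passage to models.* The colimit is therefore $\varinjlim R\Gamma(\mathcal Y,\mathcal O/\varpi)$, taken over the proper flat $L^+$-models $\mathcal Y$ of all the curves $Y$. Since $L$ is algebraically closed, the semistable models are cofinal [Te, Thm. 1.5]. For such a model, $G=\operatorname{Pic}^0_{\mathcal Y/L^+}$ is semi-abelian [BLR, 9.4/1], and
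$$H^0(\mathcal Y,\mathcal O/\varpi)=L^+/\varpi,\qquad H^1(\mathcal Y,\mathcal O/\varpi)=\operatorname{Lie}(G)/\varpi .$$
There is no higher cohomology.

Let $Y'\to Y$ be the maximal abelian étale cover of exponent $p$. Extend it to a map $\mathcal Y'\to\mathcal Y$ with $\mathcal Y'$ semistable. The pullback $G\to G'$ kills the generic fibre of $G[p]$. It therefore kills $G[p]$, because $G[p]$ is flat and $G'$ is separated. Since $[p]:G\to G$ is faithfully flat, the pullback factors through $[p]$. It is thus zero on Lie algebras modulo $\varpi$. This proves (3.1).

*Step 3: dévissage.* On geometric stalks one sees that
$$(g_*\mathbb F_p)^{\rm ad}\otimes\mathcal O^+/\varpi=Rg^{\rm ad}_*(\mathcal O^+/\varpi).$$
Let $\eta$ be the inclusion of the generic point of $\mathbb P^1_L$, and $\bar\eta$ the map from $\operatorname{Spec}\Omega$. The sheaf
$$I=R\bar\eta_*\mathbb F_p=\varinjlim g_*\mathbb F_p$$
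has cohomology $\mathbb F_p$, in degree $0$. So (3.1) says that $\tau_I$ is an isomorphism.

The standard resolution of Galois cohomology represents $R\eta_*\mathbb F_p$ by a bounded below complex of direct sums of copies of $I$. Hence $\tau$ is an isomorphism for $R\eta_*\mathbb F_p$.

The cohomology sheaves of the cone of $\mathbb F_p\to R\eta_*\mathbb F_p$ have zero generic stalk. They are therefore direct sums of skyscraper sheaves, for which $\tau$ is clearly an isomorphism. So $\tau_{\mathbb F_p}$ is an isomorphism. ∎

## 4. Proof of Theorem C

### Étale base change on models

For $x\in J\mathbb A$ and $0\le i<m$, we have $p^ix^{p^{m-1-i}}\in J^m\mathbb A$. The last ghost component therefore defines a ring map
$$W_m(\mathcal O^+/\varpi)\to\mathbb A/J^m .$$
Write $W_R=W_m(R/\varpi)$. The functor $W_m$ preserves étale maps and commutes with base change of étale maps [BMS, Thm. 10.4].

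Call an $\mathbb A/J^m$-module *quasi-coherent* if, étale locally, it is the cokernel of a map of free modules. Such a module comes from the étale site. The sheaf $\mathbb B$ is an example, with $m=a+b$. For $\mathcal O^+/p$, the next lemma goes back to Zavyalov [Z].

**Lemma 4.1.** *Let $\operatorname{Spf}R'\to\operatorname{Spf}R$ be an étale map of admissible formal $\mathcal O_C$-schemes. Let $V$ be a rigid space over $(\operatorname{Spf}R)_\eta$, and let $e:V'\to V$ be its base change. For $\mathcal N$ quasi-coherent on $V$,*
$$H^j(V,\mathcal N)\otimes_{W_R}W_{R'}\xrightarrow{\sim}H^j(V',\mathcal N).$$

*Proof.* Cohomology on $V$ commutes with filtered colimits, hence with flat tensor products. So it suffices to check that $\mathcal N\otimes_{W_R}W_{R'}\to Re_*e^{-1}\mathcal N$ is an isomorphism at each geometric point $s=\operatorname{Spa}(L,L^+)$.

The inverse image of $\mathbb A/J^m$ on $|s|=\operatorname{Spec}W_{L^+}$ is an iterated extension of Frobenius twists of the structure sheaf of $\operatorname{Spec}(L^+/\varpi)$. It is thus quasi-coherent in the usual sense. So is the inverse image of $\mathcal N$.

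The étale map $\operatorname{Spf}(L^+\widehat\otimes_RR')\to\operatorname{Spf}L^+$ is a local isomorphism. Hence $V'\times_Vs$ has the same underlying space as the affine scheme $\operatorname{Spec}(W_{L^+}\otimes_{W_R}W_{R'})$, and its étale cohomology is the Zariski cohomology of that scheme. The inverse image of $\mathcal N$ is the quasi-coherent sheaf attached to $\mathcal N_s\otimes_{W_R}W_{R'}$. The claim follows. ∎

In particular, on any model $\mathfrak Z$ of $V$, the rule $\mathfrak U\mapsto H^j(\mathfrak U_\eta,\mathcal N)$ on affine opens defines a quasi-coherent $W_m(\mathcal O_{\mathfrak Z}/\varpi)$-module $F_{\mathfrak Z}$. Comparing stalks gives
$$R^j\lambda_*\mathcal N=\varinjlim_{\mathfrak Z}\operatorname{sp}^{-1}F_{\mathfrak Z}.\tag{4.1}$$

**Lemma 4.2.** *In Lemma 4.1 take $V=(\operatorname{Spf}R)_\eta$. Then*
$$H^i(V_{\mathrm{an}},R^j\lambda_*\mathcal N)\otimes_{W_R}W_{R'}\xrightarrow{\sim}H^i(V'_{\mathrm{an}},R^j\lambda_*\mathcal N).$$

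*Proof.* Let $\mathfrak Z$ run through the admissible blow-ups of $\operatorname{Spf}R$, and let $\mathfrak Z'$ be its base change to $R'$.

The $\mathfrak Z'$ are cofinal among the models of $V'$. Indeed, given an admissible blow-up of $\operatorname{Spf}R'$, choose $\mathfrak Z$ over which its strict transform is flat. The strict transform is then flat over $\mathfrak Z'$, since $\mathfrak Z'\to\mathfrak Z$ is étale. A flat admissible blow-up is an isomorphism, which proves cofinality.

Compute the cohomology of $F_{\mathfrak Z}$ and $F_{\mathfrak Z'}$ with a finite affine cover of $\mathfrak Z$ and its preimage. By Lemma 4.1, the second Čech complex is the flat base change of the first. Now apply (4.1). ∎

### Lines and discs

Let $D$ be the closed unit disc. On any rigid space, let $\mathcal H^j_l$ be the analytic sheaf associated with $U\mapsto H^j(U\times D^l,\mathbb B)$. Thus $\mathcal H^j_0=R^j\lambda_*\mathbb B$.

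The use of the projective line in the next proof is inspired by Gabber's effacement argument [CHK].

**Lemma 4.3.** *Let $\bar f:\mathbb P^1_V\to V$ and $f:D\times V\to V$ be the projections.*

1. *We have $\bar f_*\mathcal H^j_l\cong\mathcal H^j_l$ and $R^1\bar f_*\mathcal H^j_l\cong\mathcal H^{j-1}_l$. The higher direct images vanish.*
2. *We have $Rf_*\mathcal H^j_l\cong\mathcal H^j_{l+1}$, concentrated in degree $0$.*

*Proof.* Fix $l$ and write $\mathcal H^j=\mathcal H^j_l$. Consider maps $g:\mathfrak Z\to\mathfrak V$, where $\mathfrak V$ is a model of $V$ and $\mathfrak Z$ is an admissible blow-up of $\mathbb P^1_{\mathfrak V}$ that is flat over $\mathfrak V$. By flattening, these are cofinal among the models of $\bar f$. Let $\iota:\mathfrak Z^\circ\to\mathfrak Z$ be the preimage of $\mathbb A^1_{\mathfrak V}$, with coordinate $t$. It is an affine open immersion.

By Lemma 4.1, the rule $\mathfrak U\mapsto H^j(\mathfrak U_\eta\times D^l,\mathbb B)$ defines a quasi-coherent module $F$ on $W_m(\mathfrak Z/\varpi)$. As in (4.1),
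$$R^i\bar f_*\mathcal H^j=\varinjlim\operatorname{sp}^{-1}R^ig_*F,\qquad R^if_*\mathcal H^j=\varinjlim\operatorname{sp}^{-1}R^ig_*(\iota_*\iota^*F).$$

The map $g$ is projective with one-dimensional fibres. Locally on $\mathfrak V$, graded prime avoidance gives two sections of an ample line bundle without common zero, so $\mathfrak Z$ is a union of two affine opens. Therefore $R^ig_*=0$ on quasi-coherent modules for $i\ge2$, and $R^1g_*$ is right exact on them. This proves the vanishing in degrees $\ge2$ in both assertions.

The map
$$\bigoplus_{r\ge0}F\to\iota_*\iota^*F,\qquad(x_r)\mapsto\sum_r[t]^rx_r$$
is surjective. This is clear over $\mathfrak Z^\circ$, and over the other standard chart the target is the localization of $F$ at $[t^{-1}]$. Right exactness gives:

$(*)$ *The sheaf $R^1f_*\mathcal H^j$ is generated, under multiplication by powers of $[t]$, by the image of $R^1\bar f_*\mathcal H^j$.*

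The Leray spectral sequences and Proposition 3.1 give exact sequences, compatible with restriction:
$$0\to R^1\bar f_*\mathcal H^{j-1}\to\mathcal H^j\oplus\mathcal H^{j-2}c_1\to\bar f_*\mathcal H^j\to0,$$
$$0\to R^1f_*\mathcal H^{j-1}\to\mathcal H^j_{l+1}\to f_*\mathcal H^j\to0.$$
In the first sequence, the summand $\mathcal H^{j-2}c_1$ maps to zero because $\mathcal O(1)$ is locally trivial. The summand $\mathcal H^j$ injects, as one sees by restricting to the zero section. Hence $R^1\bar f_*\mathcal H^{j-1}=\mathcal H^{j-2}c_1$, which proves (1).

The class $c_1$ vanishes on $D\times V$. By the second sequence, the restriction $R^1\bar f_*\mathcal H^{j-1}\to R^1f_*\mathcal H^{j-1}$ is therefore zero. By $(*)$ its target is zero. This proves (2). ∎

### End of the proof

Call $V$ *good* if $H^i((V\times D^l)_{\mathrm{an}},\mathcal H^j_0)=0$ for all $i>0$ and all $j,l$. Repeated use of Lemma 4.3(2) shows that a point is good.

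Suppose that $V$ is good and that $z\in\mathcal O^+(V)$ is invertible in $\mathcal O(V)$. We claim that the relative annulus
$$V_z=\{|z|\le|t|\le1\}\subset\mathbb P^1_V$$
is good.

Put $V'=V\times D^l$. The space $\mathbb P^1_{V'}$ is the union of $\{|t|\le1\}$ and $\{|t|\ge|z|\}$. Both are isomorphic to $V'\times D$, and their intersection is $V_z\times D^l$. Mayer–Vietoris gives an exact sequence
$$H^i(V'\times D,\mathcal H^j_0)^{\oplus2}\to H^i(V_z\times D^l,\mathcal H^j_0)\to H^{i+1}(\mathbb P^1_{V'},\mathcal H^j_0).$$
Let $i>0$. The left term vanishes. By Lemma 4.3(1), the right term is built from subquotients of $H^{i+1}(V',\mathcal H_0^j)$ and $H^i(V',\mathcal H_0^{j-1})$, so it also vanishes. This proves the claim.

Now let
$$R^\square=\mathcal O_C\langle T_0,\dots,T_r,T_{r+1}^{\pm1},\dots,T_d^{\pm1}\rangle/(T_0\cdots T_r-\pi),$$
where $\pi$ may be any nonzero element of $\mathcal O_C$. Its generic fibre is an iterated annulus. It is defined by
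$$|\pi/(T_1\cdots T_{i-1})|\le|T_i|\le1\quad(1\le i\le r),\qquad|T_i|=1\quad(i>r).$$
So Theorem C holds for $R^\square$. By Lemma 4.2 it holds for every étale $R^\square$-algebra. By Lemma 4.2 and faithful flatness, it holds for every affine semistable formal scheme. ∎

## 5. The local comparison

Let $\mathfrak X$ be a quasi-compact separated semistable formal scheme over $\mathcal O_C$, in the sense of [T, Def. 1.4], and let $\mathfrak X_\Delta$ be its log prismatic site. Complete modules and complete crystals are classically $J$-adically complete. A *framed* affine is $\operatorname{Spf}R$ together with an étale map $R^\square\to R$.

### Results quoted from [T]

An object $B$ of $\mathfrak X_\Delta$ is a *strong covering object* if, for every log prism $B'$ in the site, the coproduct $B'\sqcup B$ exists and is a flat cover of $B'$.

- **(T1)** Every perfect prism over $\mathfrak X$ underlies a unique object of $\mathfrak X_\Delta$ [T, Prop. 1.23].
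- **(T2)** Complete crystals have no higher cohomology on objects of the site. Their cohomology is computed by the Čech nerve of any strong covering object [T, Lemma 1.17 and its proof].
- **(T3)** A framing of $\mathfrak Y=\operatorname{Spf}R$ gives a strong covering object $A(R)$ of $\mathfrak Y_\Delta$ with $A(R)/\tilde\xi=R$. The group $\Gamma=\bigoplus_{i=1}^d\mathbb Z_p\gamma_i$ acts on it, trivially modulo $\mu\tilde\xi$ [T, §3.3, Lemma 3.4].
- **(T4)** Let $\mathcal F$ be a complete crystal such that $E=\mathcal F(A(R))$ has no $\mu$-torsion. The continuous action of $\Gamma$ on $E$ is trivial modulo $\mu$. The operators $\nabla_i=(\gamma_i-1)/\mu$ are topologically quasi-nilpotent. There is an isomorphism $R\Gamma(\mathfrak Y_\Delta,\mathcal F)\simeq\operatorname{Kos}(E;\nabla)$, given on $H^0$ by evaluation [T, Lemma 3.17, Prop. 3.19, Thm. 3.22].

Let $U=\mathfrak Y_\eta$, and let $U_\infty\to U$ be the standard affinoid perfectoid $\Gamma$-torsor. There is a $\Gamma$-equivariant map of log prisms $A(R)\to A_\infty:=\mathbb A(U_\infty)$. The monomial basis gives
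$$A_\infty=A(R)\widehat\otimes_{A(R^\square)}A^\square_\infty,\qquad A^\square_\infty=\widehat{\bigoplus}_{a\in\mathbb Z[1/p]^d}Ae_a,\qquad\gamma_ie_a=q^{a_i}e_a ,$$
and $A(R^\square)$ is the part with $a\in p\mathbb Z^d$ [T, §4.3].

Grouping the indices by their class $\chi$ modulo $p\mathbb Z^d$ gives a decomposition of $A(R)$-modules
$$A_\infty=\widehat\bigoplus_\chi N_\chi,\qquad N_0=A(R).$$
The $N_\chi$ need not be flat over $A(R)$ (see [CK, §1.4]), and we do not assume that they are.

### Coefficients

Call a module or sheaf *regular* if $p,\mu$ is a regular sequence on it. For a complete module $M$, this is equivalent to exactness of all the sequences
$$0\to M/(p^a,\mu^b)\xrightarrow{p}M/(p^{a+1},\mu^b)\to M/(p,\mu^b)\to0$$
and of their analogues for $\mu$. Hence a completed tensor product with a completely flat module preserves regularity.

**Definition 5.1.** Let $c\ge0$. A complete crystal $\mathcal F$ is *$c$-flat on a framed affine* if $E=\mathcal F(A(R))$ is regular and the endomorphisms $p^c$ and $\mu^c$ of $E$ each factor through a complete, completely flat $A(R)$-module. It is *$c$-flat* if this holds on a finite étale cover of $\mathfrak X$ by framed affines.

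For $c=0$ this means that $E$ is completely flat. The condition passes to affines étale over a given framed affine. We use it through the following immediate consequence.

**(P)** *An $A$-linear functor on complete $A(R)$-modules that vanishes on completely flat modules sends $E$ to an object killed by $p^c$ and by $\mu^c$.*

By (T1) we can form the sheaf $\mathbb M'$ on $\mathfrak X_{\eta,\mathrm{proet}}$ associated with $S\mapsto\mathcal F(\mathbb A(S),(\tilde\xi))$. Here $S$ runs through the affinoid perfectoid objects lying over affine opens of $\mathfrak X$. Put
$$M^\natural=\ker\big(M[1/p]\oplus M[1/\mu]\to M[1/p\mu]\big),\qquad\mathbb M(\mathcal F)=(\mathbb M')^\natural .$$

Over $U_\infty$, the sheaf $\mathbb M'$ is associated with $S\mapsto E\widehat\otimes_{A(R)}\mathbb A(S)$, which is regular when $E$ is completely flat. So by (P), both $p^c$ and $\mu^c$ kill the $p$-power torsion of $\mathbb M'$, its $\mu$-power torsion, and the kernel and cokernel of $\mathbb M'\to\mathbb M(\mathcal F)$. It follows that $\mathbb M(\mathcal F)=\mathbb M'[1/p]\cap\mathbb M'[1/\mu]$ inside $\mathbb M'[1/p\mu]$. This sheaf is regular.

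Fix $c$. We make two definitions for objects that may depend on $n$.

- A graded module or sheaf is *$c$-bounded* if in each degree it is killed by $p^{cN}$ for some $N$ independent of $n$.
- A complex is *negligible* if its cohomology is $c$-bounded and is also killed, in each degree, by a power of $\mu$ independent of $n$.

**For $c=0$, negligible means acyclic.** Since $H^j(Q)/\mu$ embeds in $H^j(Q/\mu)$, we have the criterion
$$\mu^bH^j(Q)=0\ \text{ and }\ p^aH^j(Q/\mu)=0\quad\Longrightarrow\quad p^{ab}H^j(Q)=0.\tag{5.1}$$

**Proposition 5.2.** *Let $\mathcal F$ be $c$-flat on the framed affine $\mathfrak Y$, and put $\mathbb M=\mathbb M(\mathcal F)$. There are maps*
$$\kappa_n:\operatorname{Kos}(E;\nabla)/p^n\to\Phi_n(U,\mathbb M),$$
*natural in $\mathcal F$ and $n$, with negligible cones. Hence their limit $\kappa:\operatorname{Kos}(E;\nabla)\to\Phi(U,\mathbb M)$ has negligible cone.*

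*Proof.* Put $E_\infty=E\widehat\otimes_{A(R)} A_\infty$. The Čech nerve $U_\infty\times\Gamma^\bullet$ gives maps
$$K_1=R\Gamma(\Gamma,E)/p^n\ \to\ K_2=R\Gamma(\Gamma,E_\infty)/p^n\ \to\ K_3=R\Gamma(U,\mathbb M/p^n).$$
Continuous $\Gamma$-cohomology is computed by the Koszul complex on the $\gamma_i-1$ [BMS, Lemma 7.3]. As $E$ is regular, $L\eta K_1=\operatorname{Kos}(E;\nabla)/p^n$. Define $\kappa_n$ as the composite
$$L\eta K_1\to L\eta K_2\to L\eta K_3\xrightarrow{\rm(D4)}\Phi_n(U,\mathbb M).$$

A bar will denote ordinary reduction modulo $(p^n,\mu)$. Since $\Gamma$ acts trivially on $\overline{A(R)}$ and $\bar E$, their elements descend to sections over $U$. Thus
$$\mathcal N:=\overline{\mathbb M'}\cong\bar E\otimes_{\overline{A(R)}}\bar{\mathbb A}.\tag{5.2}$$
In particular $\mathcal N$ is quasi-coherent. The map $\mathcal N\to\bar{\mathbb M}$ has $c$-bounded kernel and cokernel.

*Step 1: $L\eta K_1\to L\eta K_2$ is an isomorphism.* We adapt the calculation of [MT] and [T, §4].

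Let $\chi\ne0$. Choose a representative $a$ and an index $i$ with $a_i\notin p\mathbb Z$. Then $g=q^{a_i}-1$ divides $\mu$. On $N_\chi$ we can write $\gamma_i=q^{a_i}(1+\mu\tilde\xi\partial)$ for an $A$-linear operator $\partial$. On $E\widehat\otimes N_\chi$ it follows that
$$\gamma_i-1=g\big(1+q^{a_i}(\mu/g)\nabla'\big),\qquad\nabla'=\nabla_i\otimes(1+\mu\tilde\xi\partial)+1\otimes\tilde\xi\partial .$$
The twisted Leibniz rule shows that $\nabla'$ is well defined on the tensor product. It commutes with $\Gamma$.

Modulo $J$, the operator $\nabla'$ equals $\nabla_i\otimes1$, which is locally nilpotent by (T4). So $\nabla'$ is locally nilpotent modulo every power of $J$, and the factor in parentheses is invertible. Multiplication by $\mu$ is therefore null-homotopic on the Koszul complex of $E\widehat\otimes N_\chi$.

These homotopies are $A$-linear, so they extend to the completed sum over all $\chi\neq0$. Now apply (D1).

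*Step 2: the kernel of $H^\bullet(K_2/\mu)\to H^\bullet(K_3/\mu)$ is $c$-bounded.* Here "almost" refers to the idempotent ideal $\mathfrak a=W_n(\mathfrak m_{C^\flat})$ of $A/p^n$, which contains $\mu$. We first show that
$$H^j(\Gamma,\bar A_\infty)\to H^j(U,\bar{\mathbb A})\tag{5.3}$$
is injective.

This map is the flat base change of the map for $R^\square$ along $W_{R^\square}\to W_R$. For the target this is Lemma 4.1. For the source it follows from $\bar A_\infty=\bar A_\infty^\square\otimes_{W_{R^\square}}W_R$, which can be checked modulo $p$. So assume $R=R^\square$.

The map (5.3) is an almost isomorphism by [Sch, Lemma 4.10]. It thus suffices to show that its source has no nonzero element killed by $\mathfrak a$.

For each $a$, choose a basis of $\Gamma$ in which all vectors but one fix $e_a$. Then $H^j(\Gamma,\bar Ae_a)$ is a sum of copies of the kernel and cokernel of an element $q^b-1$ on $\bar A$. Both are isomorphic to $A/(p^n,\varphi^{-r}\mu)$ for some $r\ge0$. This module is an iterated extension of copies of $\mathcal O_C^\flat/(\epsilon^{1/p^r}-1)$, so it has no nonzero almost zero element. Hence (5.3) is injective.

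It follows that $H^j(\Gamma,\bar E\otimes\bar A_\infty)\to H^j(U,\bar E\otimes\bar{\mathbb A})$ is injective when $\bar E$ is flat. By (P), its kernel is killed by $p^c$ in general. Finally, $K_2/\mu\to K_3/\mu$ factors as
$$K_2/\mu\to R\Gamma(\Gamma,\bar E\otimes\bar A_\infty)\to R\Gamma(U,\mathcal N)\to K_3/\mu .$$
The cones of the two outer maps have $c$-bounded cohomology. For the first map, apply (P) to the higher Koszul homology of $(p^n,\mu)$ on each term $E\widehat\otimes\mathbb A(U_\infty\times\Gamma^r)$. For the last map, use the remark after (5.2).

*Step 3: $L\eta K_2\to L\eta K_3$ has negligible cone.* This is a variant of [BMS, Lemma 8.11].

Suppose for the moment that $E$ is a completely flat module. Consider a covering of affinoid perfectoid objects over $U_\infty$. The augmented Čech complex of $S\mapsto(E\widehat\otimes\mathbb A(S))/p^n$ has $\mu$-complete terms without $\mu$-torsion. Modulo $\mu$ it is almost exact, by [Sch, Lemma 4.10] and flatness. So it is almost exact. By Cartan's criterion,
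$$(E\widehat\otimes\mathbb A(S))/p^n\to R\Gamma(S,\mathbb M/p^n)$$
is an almost isomorphism.

Return to the given $E$. By (P), the cohomology of the cone of this map is killed by $\mathfrak ap^c$ and by $\mathfrak a\mu^c$. Apply this to $S=U_\infty\times\Gamma^r$, and let $Q=\operatorname{Cone}(K_2\to K_3)$. We find that $H^j(Q)$ is killed by $\mu p^{cN}$ and by $\mu^{cN+1}$, with $N$ depending only on $j$.

By (D1) and (D2), the Bockstein complex $H^\bullet(Q/\mu)$ has $c$-bounded cohomology. By Step 2, the sequence of Bockstein complexes
$$0\to H^\bullet(K_2/\mu)\to H^\bullet(K_3/\mu)\to H^\bullet(Q/\mu)\to0$$
is exact up to $c$-bounded modules. So the cone of $L\eta K_2\to L\eta K_3$, reduced modulo $\mu$, has $c$-bounded cohomology. By (D1) and the second bound on $H^j(Q)$, the cohomology of this cone is also killed by bounded powers of $\mu$. Apply (5.1).

*Step 4: $L\eta K_3\to\Phi_n(U,\mathbb M)$ has negligible cone.* Both sides map to $K_3$ by (D3). So the cohomology of the cone is killed in each degree by a bounded power of $\mu$. Modulo $\mu$, the map is
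$$\big(H^\bullet(U,\bar{\mathbb M}),\beta\big)\to R\Gamma\big(U_{\mathrm{an}},(R^\bullet\lambda_*\bar{\mathbb M},\beta)\big).$$

If $\bar E$ is flat, then $H^i(U_{\mathrm{an}},R^j\lambda_*(\bar E\otimes\bar{\mathbb A}))=0$ for $i>0$, by Theorem C and Lazard's theorem. By (P) and (5.2), the groups $H^i(U_{\mathrm{an}},R^j\lambda_*\bar{\mathbb M})$ with $i>0$ are $c$-bounded in general.

By the Leray spectral sequence, each map $H^j(U,\bar{\mathbb M})\to R\Gamma(U_{\mathrm{an}},R^j\lambda_*\bar{\mathbb M})$ has a cone with $c$-bounded cohomology. Filter the Bockstein complexes by their terms and apply (5.1). ∎

## 6. The global comparison

Let $\mathcal F$ be $c$-flat. For $\mathfrak Y$ étale over $\mathfrak X$, write $\Phi(\mathfrak Y,\mathcal F)=\Phi(\mathfrak Y_\eta,\mathbb M(\mathcal F))$, and similarly for $\Phi_n$. These satisfy Zariski descent by definition.

**Lemma 6.1.** *Let $\mathfrak Y$ be affine, and let $\mathfrak Y^\bullet$ be the Čech nerve of an affine étale cover. The map $\Phi_n(\mathfrak Y,\mathcal F)\to\operatorname{Tot}\Phi_n(\mathfrak Y^\bullet,\mathcal F)$ has negligible cone. The same holds for $\Phi$.*

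*Proof.* Pro-étale cohomology satisfies descent. By (D3), the cohomology of the cone is therefore killed in each degree by a bounded power of $\mu$.

Modulo $\mu$, filter the Bockstein complex by its terms. Up to $c$-bounded sheaves these terms are $R^j\lambda_*\mathcal N$, with $\mathcal N$ quasi-coherent by (5.2). The groups $H^i((-)_{\eta,\mathrm{an}},R^j\lambda_*\mathcal N)$ have exact augmented Čech complexes, by Lemma 4.2 and faithfully flat descent. Apply (5.1) and pass to the limit. ∎

The map $\kappa$ depends on a framing. To obtain a global map we use Berthelot's linearization technique, which also appears in [T, §3].

**Theorem 6.2.** *For every $c$-flat crystal $\mathcal F$ there are maps*
$$R\Gamma(\mathfrak X_\Delta,\mathcal F)\xrightarrow{\ \alpha\ }\Psi\xleftarrow{\ \rho\ }\Phi(\mathfrak X,\mathcal F)$$
*with negligible cones. Modulo negligible complexes, the isomorphism $\rho^{-1}\alpha$ is independent of choices and functorial in $\mathcal F$.*

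*Proof.* Choose a strong covering object $B$ of $\mathfrak X_\Delta$. One exists: take the product of the rings $A(R)$ for a finite étale cover by framed affines. Their maps to $\mathfrak X$ are affine because $\mathfrak X$ is separated, so (T3) applies.

Let $B^\bullet$ be the Čech nerve of $B$, and put
$$\mathcal F^r(B')=\mathcal F(B'\sqcup B^r)=\mathcal F(B')\widehat\otimes_{B'}(B'\sqcup B^r).$$
The algebra $B'\sqcup B^r$ is completely flat over $B'$, and its formation commutes with base change. So $\mathcal F^\bullet$ is a cosimplicial $c$-flat crystal. By flat descent, $\mathcal F(B')\to\mathcal F^\bullet(B')$ is a resolution.

By (T2), $\mathcal F^r$ is the derived direct image of the restriction of $\mathcal F$ to $B^r$. Let $\mathfrak Y$ be $\mathfrak X$ or an affine étale over $\mathfrak X$, and let $B^r_{\mathfrak Y}$ be the corresponding étale $B^r$-algebra. Then
$$R\Gamma(\mathfrak Y_\Delta,\mathcal F^r)=\mathcal F(B^r_{\mathfrak Y}),\qquad R\Gamma(\mathfrak Y_\Delta,\mathcal F)=\operatorname{Tot}\mathcal F(B^\bullet_{\mathfrak Y}).$$

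The complex $\Phi(\mathfrak Y,\mathcal F^r)$ lies in degrees $\ge0$. Its $H^0$ is $\varprojlim H^0(\mathfrak Y_\eta,\mathbb M(\mathcal F^r)/p^n)$, which receives the global sections of $\mathcal F^r$. We obtain maps, natural in $\mathfrak Y$,
$$\operatorname{Tot}\mathcal F(B^\bullet_{\mathfrak Y})\xrightarrow{\ \alpha\ }\operatorname{Tot}\Phi(\mathfrak Y,\mathcal F^\bullet)\xleftarrow{\ \rho\ }\Phi(\mathfrak Y,\mathcal F).$$
Let $\Psi$ be the middle term for $\mathfrak Y=\mathfrak X$.

A totalization of negligible complexes that are uniformly bounded below is negligible, since each cohomological degree involves finitely many terms. By Zariski descent and Lemma 6.1, it therefore suffices to treat a framed affine $\mathfrak Y$ on which $\mathcal F$ is $c$-flat. Put $E^r=\mathcal F^r(A(R))$.

The $r$-th component of $\alpha$ factors as
$$\mathcal F(B^r_{\mathfrak Y})\to\operatorname{Kos}(E^r;\nabla)\xrightarrow{\kappa}\Phi(\mathfrak Y,\mathcal F^r).$$
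The first map is an isomorphism by (T4). The second has negligible cone by Proposition 5.2.

For $\rho$, naturality of $\kappa$ reduces us to $\operatorname{Kos}(E;\nabla)\to\operatorname{Tot}\operatorname{Kos}(E^\bullet;\nabla)$. This is an isomorphism because $E\to E^\bullet$ is a resolution.

Finally, the construction is functorial in $\mathcal F$ and in $B$. Any two strong covering objects map to their coproduct, which is again one. So $\rho^{-1}\alpha$ does not depend on $B$. ∎

## 7. Proof of Theorem A

Put $\mathfrak X=X_{\mathcal O_C}$, and let $\mathcal G$ be the pullback of $j_*\mathcal E$ to $\mathfrak X_\Delta$. On a framed affine of $X$, let $R_{\mathfrak S}$ be the Breuil–Kisin log prism and put $\mathfrak M=(j_*\mathcal E)(R_{\mathfrak S})$. Let $P(u)$ be the Eisenstein polynomial of $\pi$; its image in $A$ generates $(\tilde\xi)$. We quote three more results.

- **(T5)** $R\Gamma_A(X,\mathcal E)\simeq R\Gamma(\mathfrak X_\Delta,\mathcal G)$, compatibly with Frobenius [T, Prop. 7.4, Rem. 7.5].
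- **(T6)** The module $\mathfrak M$ is finitely generated. The modules $\mathfrak M[1/p]$ and $\mathfrak M[1/P]$ are projective, with intersection $\mathfrak M$. The ring $A(R)$ is flat over $R_{\mathfrak S}$, and $\mathcal G(A(R))=\mathfrak M\otimes_{R_{\mathfrak S}}A(R)$ [T, Rem. 6.10, Lemmas 6.5 and 7.3].
- **(T7)** There is a canonical Frobenius-equivariant isomorphism $\mathbb M(\mathcal G)[1/\mu]\cong T\otimes\mathbb A[1/\mu]$, functorial in affinoid perfectoid objects [T, Lemma 5.5(1)].

**The crystal $\mathcal G$ is $c$-flat.** By (T6), the sequence $p,P$ is regular on $\mathfrak M$. Since $\tilde\xi\equiv\mu^{p-1}\pmod p$, the module $E=\mathcal G(A(R))$ is regular.

The elements of $A$ whose action on $E$ factors through a finite free $A(R)$-module form an ideal. By (T6) it contains powers of $p$ and $\tilde\xi$, hence a power of $J$. So $\mathcal G$ is $c$-flat for some $c$. If $j_*\mathcal E$ is locally free, we may take $c=0$.

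It remains to describe $\mathbb M(\mathcal G)$ in terms of $T$.

### The de Rham lattice

Let $T$ be a $\mathbb Z_p$-local system on a rigid space $V$ over $K$. Call a $\mathbb B^+_{\rm dR}$-lattice $\Xi\subset T\otimes\mathbb B_{\rm dR}$ a *de Rham lattice* if $\Xi/\xi\Xi$ is, étale locally on $V$, a direct summand of a finite free $\widehat{\mathcal O}$-module. For de Rham $T$, the lattice $\mathbb M_0$ of [Sch, §7] has this property. The property is preserved by pullback.

**Lemma 7.1.** *Every map of local systems preserves de Rham lattices. In particular $T$ has at most one, denoted by $\Xi(T)$.*

*Proof.* Locally, the map sends $\Xi$ into $\xi^r\Xi'$ for some $r\in\mathbb Z$. Suppose $r<0$. For $W$ affinoid and étale over $V$, Tate's theorem gives
$$H^0(W,\widehat{\mathcal O}(r))=(\mathcal O(W)\widehat\otimes_KC(r))^{\operatorname{Gal}(\overline K/K)}=0 .$$
So the induced map $\Xi/\xi\to(\Xi'/\xi)(r)$ vanishes, and we may increase $r$ by one. ∎

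The next lemma is a relative form of [BMS, Lemma 3.23].

**Lemma 7.2.** *Let $S\in X_{C,\mathrm{proet}}$ be affinoid perfectoid, and let $y\in\mathbb A(S)[1/\mu]$. If $\varphi^r(y)\in\mathbb B^+_{\rm dR}(S)$ for all $r\ge0$, then $y\in\mathbb A(S)$.*

*Proof.* By induction on the order of the pole, assume $z=\mu y\in\mathbb A(S)$. Then $\theta\varphi^r(z)=0$ for all $r\geq 0$.

The kernel of $\theta\varphi^r$ is generated by $\varphi^{-r}(\xi)$, and $\theta\varphi^r(\mu/\varphi^{-r}\mu)=p^r$ is a nonzero divisor. By induction, $z$ is divisible by $\mu/\varphi^{-r}\mu$ for every $r$.

The object $S$ is a limit of reduced affinoids of finite type along surjective maps. So $\widehat{\mathcal O}^+(S)$ and its tilt are the full rings of power-bounded elements. Since $z\bmod p$ is divisible by all the elements $(\epsilon-1)^{1-1/p^r}$, it is divisible by $\epsilon-1$.

Write $z=\mu z_0+pz_1$. Then $z_1$ is again killed by every $\theta\varphi^r$. Iterating and using $p$-completeness gives $z\in\mu\mathbb A(S)$. ∎

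The following description is modelled on Fargues's classification of Breuil–Kisin–Fargues modules.

**Proposition 7.3.** *The local system $T$ attached to $\mathcal E$ has a de Rham lattice, and (T7) identifies $\mathbb M(\mathcal G)$ with $\mathbb M(T)$.*

*Proof.* The definition of $\mathbb M(\mathcal G)$ and the isomorphism (T7) are functorial in $S$, and the ideal $(\mu)$ is Galois stable. So both make sense on $X_{\eta,\mathrm{proet}}$.

Work on a framed affine of $X$. Over $U_\infty$, the factorizations through finite free modules give $\mathbb M(\mathcal G)=(\mathfrak M\otimes\mathbb A)^\natural$. Hence
$$\Xi:=\mathbb M(\mathcal G)\otimes_{\mathbb A}\mathbb B^+_{\rm dR}$$
is a lattice, equal to $\mathfrak M[1/p]\otimes\mathbb B^+_{\rm dR}$ over $U_\infty$.

Let $g$ belong to the Galois group of $U_\infty$ over the generic fibre of the framed affine over $K$. The map of log prisms $\iota:R_{\mathfrak S}\to A_\infty$ sends $T_i$ to $[T_i^\flat]^p$, and $g$ multiplies these elements by $p$-adic powers of $q$. Therefore $\iota$ and $g\iota$ induce the same map of log prisms to $(A_\infty/\mu,(p))$. Indeed, they agree on $W(k)$ and the coordinates, and they agree modulo $J$, so they agree by étaleness of the framing.

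By the crystal property, the image of $\mathfrak M$ in $\Xi/\xi$ is Galois invariant. Thus $\Xi/\xi\cong\mathfrak M[1/p]\otimes\widehat{\mathcal O}$ already over $K$, and $\Xi=\Xi(T)$.

Let $x$ be a local section of $\mathfrak M\otimes\mathbb A[1/\mu]$, and let $\ell$ run through $\operatorname{Hom}(\mathfrak M,R_{\mathfrak S})$. We have
$$x\in(\mathfrak M\otimes\mathbb A)^\natural\iff\ell(x)\in\mathbb A\ \text{ for all }\ell .$$
The forward implication follows from $\mathbb A^\natural=\mathbb A$. For the converse, write a power of $p$ on $\mathfrak M$ as $\sum_i\ell_i(-)m_i$.

The iterated Frobenius identifies $\varphi^{r*}\mathfrak M$ with $\mathfrak M$ after inverting $P,\dots,\varphi^{r-1}(P)$. These elements are units in $\mathbb B^+_{\rm dR}$. Since $\mathfrak M[1/p]$ is projective, it follows that
$$\varphi^r(x)\in\Xi\iff\varphi^r(\ell(x))\in\mathbb B^+_{\rm dR}\ \text{ for all }\ell .$$
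Lemma 7.2 now gives the result. ∎

### Conclusion

Parts (1) and (2) of Theorem A follow from (T5), Theorem 6.2 and Proposition 7.3.

Galois equivariance follows by transport of structure, because $\rho^{-1}\alpha$ is independent of $B$ and $L\eta$ depends only on the ideal $(\mu)$.

For large $h$, the semilinear operator $\tilde\xi^h\varphi$ acts on $\mathcal G$, hence on $\mathcal G^\bullet$ and on all the associated sheaves. A $\varphi$-semilinear endomorphism of a complex in degrees $\ge0$ preserves $\eta_\mu$, since $\mu$ divides $\varphi(\mu)$. So this operator acts on the whole diagram of Theorem 6.2. This is the Frobenius compatibility.

Finally, each of $\mathbb M(T)$ and $T\otimes\mathbb A$ contains a bounded $\mu$-power multiple of the other, by finite generation and quasi-compactness. So (D3) identifies $\Phi(X_C,\mathbb M(T))[1/\mu]$ with the right side of (1.1). The map $\rho^{-1}\alpha$ becomes restriction to perfectoid objects, computed by the acyclic resolution $\mathcal G^\bullet$. This is the map in (1.1). ∎

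## 8. Proof of Corollary B

The complex $R\Gamma_{A_{\inf}}(X)$ of [CK] is $R\Gamma(\mathfrak X_{\mathrm{et}},A\Omega)$, where $A\Omega$ is the sheafification of $\mathfrak Y\mapsto L\eta\big(R\Gamma(\mathfrak Y_\eta,\mathbb A)^\wedge_p\big)$. By (D4), this presheaf maps naturally to $\Phi(\mathfrak Y_\eta,\mathbb A)$.

On a framed affine, its value is $L\eta R\Gamma(\Gamma,A_\infty)$ [CK, Thm. 3.20]. By Step 1 of Proposition 5.2 this is $\operatorname{Kos}(A(R);\nabla)$, and the map is $\kappa$. Proposition 5.2 and Lemma 6.1 with $c=0$ therefore give
$$R\Gamma(\mathfrak Y,A\Omega)\simeq\Phi(\mathfrak Y_\eta,\mathbb A),\qquad R\Gamma(\mathfrak Y,A\Omega)/p^n\simeq\Phi_n(\mathfrak Y_\eta,\mathbb A).\tag{8.1}$$
These isomorphisms are compatible with the maps to pro-étale cohomology.

**(1)** The right side of (8.1) is a functor of the generic fibre. This defines $f^*$ on $R\Gamma_{A_{\inf}}$. After inverting $\mu$, it is the étale pullback.

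By [CK, (1.2.1)], the derived base changes of $R\Gamma_{A_{\inf}}(X)$ along $\theta$ and along $A\to W(\bar k)$ are
$$R\Gamma_{\log\rm dR}(X/\mathcal O_K)\otimes\mathcal O_C\qquad\text{and}\qquad R\Gamma_{\log\rm cris}(X_k/W(k))\otimes W(\bar k).\tag{8.2}$$
By [CK, Thm. 6.6, §6.7, Prop. 6.8], its base change to $B^+_{\rm dR}$ has cohomology $H^i_{\rm dR}(X_\eta)\otimes_KB^+_{\rm dR}$. This identification reduces modulo $\xi$ to the first one in (8.2). After inverting $\xi$, it is the de Rham comparison isomorphism, which is functorial in $X_\eta$.

Hence the map
$$H^i_{\log\rm dR}(X/\mathcal O_K)\otimes\mathcal O_C\to H^i_{\log\rm dR}(Y/\mathcal O_K)\otimes\mathcal O_C$$
induced by $f^*$ becomes the usual de Rham pullback after inverting $p$. That pullback therefore preserves the lattices over $\mathcal O_C$. By faithful flatness, it preserves them over $\mathcal O_K$.

**(2)** Let $M,N$ be the modules attached to two models. They are finitely generated over $\Lambda=\mathcal O_K$, $W(k)$ or $\mathfrak S$. By (8.2) and Theorem A(1), they become isomorphic over $\mathcal O_C$, $W(\bar k)$ or $A$ respectively. Each of these is a flat local $\Lambda$-algebra with residue field $\bar k$.

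So some element of $\operatorname{Hom}_\Lambda(M,N)\otimes\bar k$ induces a surjection $M\otimes\bar k\to N\otimes\bar k$, and likewise with $M$ and $N$ exchanged. These elements are defined over a finite extension $k'/k$.

By Nakayama's lemma, $M$ and $N$ surject onto each other over $\Lambda\otimes_{W(k)}W(k')$. Hence they are isomorphic over that ring. Restriction of scalars gives $M^{[k':k]}\cong N^{[k':k]}$. The Krull–Schmidt theorem over the complete local ring $\Lambda$ gives $M\cong N$.

**(3)** Let $\mathcal D^j$ be the $j$-th cohomology sheaf of the Bockstein complex $(R^\bullet\lambda_*(\mathbb A/J),\beta)$ on $X_{C,\mathrm{an}}$. Consider the long exact sequence of higher direct images attached to
$$0\to\mathbb A/J\xrightarrow{\mu}\mathbb A/(p,\mu^2)\to\mathbb A/J\to0 .$$
By Theorem C, all its terms are acyclic on $\mathfrak Y_\eta$ for every affine open $\mathfrak Y\subset\mathfrak X$. The sequence is bounded below, so by induction its kernels and images are acyclic too. Hence so is $\mathcal D^j=\ker\beta/\operatorname{im}\beta$.

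By (D2), (8.1) and the Hodge–Tate comparison [CK, Thms. 4.2 and 4.11], we have, naturally in $\mathfrak Y$,
$$\mathcal D^j(\mathfrak Y_\eta)=H^j\big(R\Gamma(\mathfrak Y,A\Omega)\otimes^L_AA/J\big)\cong\Omega^j_{\log}(\mathfrak Y)/\varpi .$$
Thus
$$R\Gamma(\mathfrak X,\Omega^j_{\log}/\varpi)\cong R\Gamma(X_{C,\mathrm{an}},\mathcal D^j)$$
as complexes of $\mathcal O_C/\varpi$-modules. The right side depends only on the generic fibre. Derived base change to $\bar k$ proves (3). ∎
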